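\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}

\title[Two exponentials in every bounded domain]{Two exponentials are necessary for the two dimensional Euler equation in every smooth bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every smooth bounded planar domain, Euler flows with initial vorticity in the unit ball of $C^k$ can reach size $\exp\exp(ct^{1/(1+3k)})$ in $C^k$ at any prescribed large time $t$. No symmetry is assumed and the topology is arbitrary. In simply connected domains with a symmetry axis, we also prove double exponential growth for all times, at a nearly maximal rate, for a $C^1$-open and $L^p$-dense set of odd initial data.
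\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^2$ be a bounded domain with smooth boundary. We study the Euler equation
\begin{equation}\label{euler}
\partial_t\om+(u\cdot\nabla)\om=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\om,
\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$ and $\psi$ is constant on each component of $\partial D$. If $D$ has holes, the circulations around them are part of the data and are conserved. Smooth solutions are global by the work of Wolibner \cite{Wol}, H\"older \cite{Hol} and Kato \cite{Kato}. For real $k>0$, the best a priori bound in the H\"older space $C^k$ is
\[
\Gamma_k(t)=\sup\big\{\|\om(t)\|_{C^k}:\ u\text{ is a smooth solution},\ \|u_0\|_{L^\infty}+\|\om_0\|_{C^k}\le1\big\}.
\]
The classical theory gives $\Gamma_k(t)\le\exp\exp(Ct)$ for $t\ge1$.

Kiselev and \v Sver\'ak \cite{KS} showed that this bound is attained in the disk, by a solution that is odd with respect to a diameter and nonnegative on one side of it. Xu \cite{Xu} extended their construction to other domains with an axis of symmetry. Zlato\v s \cite{Z2} treated the half-plane, and found that the largest possible rate in the inner exponential is $\frac2\pi\|\om_0\|_{L^\infty}$. In all these examples the symmetry keeps the two signs of vorticity apart. It was asked in \cite{KS} whether the phenomenon occurs in an arbitrary smooth domain, and suggested that it should be common.

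Much less is known without symmetry. Unbounded growth at the boundary goes back to Yudovich \cite{Yud}; see also \cite{MSY}. Twisting of trajectories gives quantitative growth near stable steady states, as shown by Nadirashvili \cite{Nad} and by Drivas, Elgindi and Jeong \cite{DEJ}. For a general bounded domain we know of no earlier lower bound on $\Gamma_k$ that is faster than exponential. For the torus we refer to \cite{Den1,Z1,JYZ,AS}, and to Denisov's construction \cite{Den2} of double exponential growth on finite time intervals from data with a sufficiently large gradient. Chen and Zhang \cite{CZ} recently obtained double exponential growth on the whole plane for a solution with infinite energy and unbounded velocity.

Our main result says that there is no smooth bounded domain in which the second exponential can be removed from the a priori estimate.

\begin{theorem}\label{main}
Let $D$ be any bounded domain with smooth boundary, and let $k>0$. There is $c>0$ such that for all sufficiently large $t$,
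\begin{equation}\label{mainest}
\Gamma_k(t)\ge\exp\exp\big(c\,t^{1/(1+3k)}\big).
\end{equation}
\end{theorem}

In particular, no estimate of the form $\exp(Ct^N)$ holds in any such domain. The exponent in \eqref{mainest} tends to the exponent $1$ of the upper bound as $k\to0$. Theorem~\ref{main} follows by scaling from the next statement, in which the growth is double exponential at a fixed rate.

\begin{theorem}\label{window}
Let $D$ be any bounded domain with smooth boundary. There are positive constants $c$, $B_0$ and $C_k$, $k>0$, such that for every $B\ge B_0$ there is a smooth solution with $0\le\om_0\le2$ and $\|u_0\|_{L^\infty}+\|\om_0\|_{C^k}\le C_kB^k$ for all $k>0$, which satisfies
\[
\|\nabla\om(t)\|_{L^\infty}\ge B\exp(e^{ct})\qquad\text{for }0\le t\le B^{1/3}.
\]
\end{theorem}

The point is the length of the time interval, which is a power of the size of the data. One could try to insert a copy of a symmetric example at scale $1/B$, where the boundary is nearly flat. But Yudovich's stability estimate controls the resulting asymmetry only for a time of order $\log\log B$.

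The datum in Theorems~\ref{main} and~\ref{window} depends on the time horizon. So they fall short of a complete answer to the question in \cite{KS}, which asks for one solution growing for all times. Our last result does concern all times. It shows that fast growth is common within the odd class, with no sign condition away from the boundary and the axis.

\begin{theorem}\label{generic}
Let $D$ be smooth, bounded, simply connected and symmetric with respect to $\{x_1=0\}$. Let $X$ be the space of functions in $C^1(\overline D)$ that are odd in $x_1$. For every $0<\delta<2/\pi$ there is an open set $U\subset X$, dense in $X$ for the $L^p$ norm for every $p<\infty$, such that every $\om_0\in U$ gives
\[
\|\nabla\om(t)\|_{L^\infty}\ge\exp\exp\Big(\big(\tfrac2\pi-\delta\big)\|\om_0\|_{L^\infty}\,t\Big)\qquad\text{for all }t\ge0 .
\]
\end{theorem}

The idea behind Theorem~\ref{window} is to replace the symmetry axis by a shear. We take a stable steady flow whose vorticity is constant near the boundary, and follow one boundary particle. Seen from this particle, the fluid crosses the normal to the boundary in one direction only. A small positive addition to the vorticity, placed on the downstream side, cannot cross back. Hence at every scale it compresses the boundary at the chosen particle, whatever shape it takes later. The compression becomes very large, but it is a diagonal strain, so it moves no fluid across the normal and does not compete with the shear. This one-sided information is enough to run a shrinking region argument of the kind introduced in \cite{KS}. As in \cite{Z2}, the region sustains itself with no help from a background hyperbolic point. The argument works until the added vorticity has had time to travel around the boundary.

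\section{Preliminaries}\label{prelim}

Up to the end of Section~\ref{proof}, $C$ and $c$ are positive constants that depend only on $D$, unless stated otherwise. We write $\Phi_t$ for the flow map. It is an area preserving diffeomorphism of $\overline D$.

Let $\Sigma$ be the outer component of $\partial D$. All stream functions are normalized to vanish on $\Sigma$. Let $\mathcal R$ be a Riemann map from the unit disk onto the interior of $\Sigma$. By the Kellogg--Warschawski theorem \cite[Section 3.3]{Pom}, it extends to a smooth diffeomorphism of the closures. For small $y_0>0$, the map $f(z)=\mathcal R(e^{iz})$ therefore gives conformal coordinates
\[
z=(z_1,z_2)\in(\R/2\pi\mathbb Z)\times[0,y_0]
\]
on a neighborhood of $\Sigma$ in $\overline D$. We use the same letter for a function on $D$ and its composition with $f$. With the smooth positive function $J=|f'|^2$, the Poisson equation and the equation of trajectories become
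\begin{equation}\label{chart}
\Delta_z\psi=J\om,\qquad \dot z=J^{-1}\nabla_z^\perp\psi .
\end{equation}

We need a standard interpolation inequality.

\begin{lemma}\label{interp}
If $\varphi\in C^\infty(\overline D)$ is constant on each component of $\partial D$, then for $0<r\le r_0(D)$,
\[
\|\nabla\varphi\|_{L^\infty}\le Cr\|\Delta\varphi\|_{L^\infty}+Cr^{-1}\min\{\|\varphi\|_{L^\infty},\|\nabla\varphi\|_{L^2}\}.
\]
\end{lemma}

\begin{proof}
Fix $x\in D$. If $B_{2r}(x)\subset D$, let $E=B_{2r}(x)$ and let $\bar\varphi$ be the mean of $\varphi$ on $E$. Otherwise let $x'$ be a nearest boundary point, $E=D\cap B_{4r}(x')$ and $\bar\varphi=\varphi(x')$. The rescaled local $W^{2,4}$ estimates \cite[Theorems 9.11 and 9.13]{GT} and the Sobolev embedding give
\[
|\nabla\varphi(x)|\le Cr\|\Delta\varphi\|_{L^\infty}+Cr^{-3/2}\|\varphi-\bar\varphi\|_{L^4(E)}.
\]
The last norm is at most $Cr^{1/2}\|\varphi\|_{L^\infty}$. By the Sobolev--Poincar\'e inequality it is also at most $Cr^{1/2}\|\nabla\varphi\|_{L^2}$.
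\end{proof}

Next we construct the background flow. Fix a smooth nondecreasing function $F_0$ with $F_0=0$ on $(-\infty,-2]$ and $F_0=1$ on $[-1,\infty)$. For small $h>0$ put $F(s)=F_0(s/h^2)$ and $G(s)=\int_{-\infty}^sF$. The convex functional $\int_D(\frac12|\nabla\psi|^2+G(\psi))$ has a minimizer $\psi_*\in H^1_0(D)$. By elliptic regularity $\psi_*\in C^\infty(\overline D)$, and
\[
\om_*:=\Delta\psi_*=F(\psi_*).
\]
Thus $u_*=\nabla^\perp\psi_*$ is a steady solution. Let $V=(V_1,V_2)=J^{-1}\nabla_z^\perp\psi_*$ be its velocity in the coordinates $z$.

\begin{proposition}\label{steady}
One can choose $h$ and $0<\rho<\frac14\min\{y_0,1\}$, depending only on $D$, so that $V_1(z_1,0)$ never vanishes, and on the strip $S=\{0\le z_2\le2\rho\}$ we have
\begin{equation}\label{shear}
\partial_{z_2}V_1\ge\tfrac12,\qquad cz_2\le-\psi_*\le\tfrac12h^2 .
\end{equation}
In particular $\om_*=1$ on $S$.
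\end{proposition}

\begin{proof}
The function $\psi_*$ is subharmonic, and it is not identically zero because $F(0)=1$. Hence $\psi_*<0$ in $D$, and $\partial_{z_2}\psi_*<0$ on $\Sigma$ by Hopf's lemma. It is harmonic on the open set $\{\psi_*<-2h^2\}$, so this set is empty by the maximum principle. Lemma~\ref{interp} with $r=h$ now gives $|\nabla\psi_*|\le Ch$, with $C$ independent of $h$.

On $\Sigma$ we have $\partial_{z_1}^2\psi_*=0$, and so $\partial^2_{z_2}\psi_*=J$. Therefore
\[
\partial_{z_2}V_1(z_1,0)=1+\partial_{z_2}(J^{-1})\,\partial_{z_2}\psi_*\ge1-Ch .
\]
Fix $h$ so that the right side is at least $3/4$, and then take $\rho$ small.
\end{proof}

From now on $h$ and $\rho$ are fixed. For small $\beta>0$, let $\theta_0$ be a smooth function such that
\begin{equation}\label{data}
0\le\theta_0\le1,\qquad \operatorname{supp}\theta_0\subset\{0<z_1<2\beta,\ 0\le z_2<2\beta\}.
\end{equation}
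Solve $\Delta\varphi_0=\theta_0$ in $D$ with $\varphi_0=0$ on $\partial D$, and let $u$ be the Euler flow with $u_0=u_*+\nabla^\perp\varphi_0$. We write
\[
u=u_*+\nabla^\perp\varphi,\qquad \theta=\theta_0\circ\Phi_t^{-1},
\]
so that $\om=\om_*\circ\Phi_t^{-1}+\theta$. The following estimate is a form of Arnold's stability argument \cite{Arn}.

\begin{proposition}\label{stable}
For small $\beta$ and all $t\ge0$ we have $\|\nabla\varphi(t)\|_{L^\infty}\le C\beta^{3/4}$.
\end{proposition}

\begin{proof}
Since $\psi_*=0$ on all of $\partial D$, we have $\int\nabla\psi_*\cdot\nabla\varphi=-\int\psi_*(\om-\om_*)$. Conservation of energy thus says that
\[
\tfrac12\|\nabla\varphi\|_{L^2}^2-\int_D\psi_*\om
\]
is constant in time. Convexity of $G$ gives
\[
G(\psi_*\circ\Phi_t)\ge G(\psi_*)+\om_*(\psi_*\circ\Phi_t-\psi_*).
\]
Integrating and using that $\Phi_t$ preserves area, we get $\int\psi_*\,(\om_*\circ\Phi_t^{-1})\le\int\psi_*\om_*$. Also $\int\psi_*\theta\le0$. Hence $\int\psi_*\om(t)\le\int\psi_*\om_*$, and
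\[
\tfrac12\|\nabla\varphi(t)\|^2_{L^2}\le\tfrac12\|\nabla\varphi_0\|_{L^2}^2-\int_D\psi_*\theta_0=-\int_D\big(\tfrac12\varphi_0+\psi_*\big)\theta_0\le C\beta^3 .
\]
In the last step we used that $\varphi_0$ and $\psi_*$ vanish on $\Sigma$ and have gradients bounded by $C$. Since $|\Delta\varphi|\le2$, the claim follows from Lemma~\ref{interp} with $r=\beta^{3/4}$.
\end{proof}

\section{The Key Lemma}\label{key}

We first record an expansion of the velocity at a boundary point. It is a version of \cite[Lemma 3.1]{KS} that requires no symmetry; see \cite{Elg} for related expansions. Let $H_r=\{|z|<r,\ z_2>0\}$.

\begin{lemma}\label{expansion}
Let $\varphi\in C^1(\overline{H_{2\rho}})$ vanish on $\{z_2=0\}$, and suppose that $g=\Delta\varphi$ is bounded. Put
\[
I(r)=\frac2\pi\int_{H_{2\rho}\setminus H_r}\frac{w_1w_2}{|w|^4}\,g(w)\,dw .
\]
Then for $0\ne z\in\overline{H_\rho}$, with an absolute constant $C$,
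\[
\big|\nabla^\perp\varphi(z)-\nabla^\perp\varphi(0)-I(|z|)(-z_1,z_2)\big|\le C|z|\big(\|g\|_{L^\infty}+\rho^{-1}\|\nabla\varphi\|_{L^\infty}\big).
\]
\end{lemma}

\begin{proof}
Extend $\varphi$ and $g$ to the disk $|z|<2\rho$ as odd functions of $z_2$. In complex notation,
\[
(\partial_1\varphi-i\partial_2\varphi)(z)=\frac1{2\pi}\int_{|w|<2\rho}\frac{g(w)}{z-w}\,dw+E(z),
\]
where $dw$ is area measure, $E$ is holomorphic, and $|E|\le\|\nabla\varphi\|_{L^\infty}+C\rho\|g\|_{L^\infty}$. Subtract the same identity at $z=0$. By Cauchy's estimate, $E(z)-E(0)$ is an admissible error. The region $|w|<2|z|$ contributes $O(|z|\|g\|_{L^\infty})$. For $|w|\ge2|z|$ we have
\[
\frac1{z-w}+\frac1w=-\frac z{w^2}+O\Big(\frac{|z|^2}{|w|^3}\Big),
\]
and the remainder again contributes $O(|z|\|g\|_{L^\infty})$. Up to another such error, the main term is
\[
-\frac z{2\pi}\int_{|z|<|w|<2\rho}\frac{g(w)}{w^2}\,dw=iI(|z|)\,z ,
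\]
because $g$ is odd in $w_2$. Taking real and imaginary parts gives the lemma.
\end{proof}

We return to the solution constructed in Section~\ref{prelim}. Let $\gamma(t)=(\gamma_1(t),0)$ be the trajectory of the boundary particle that starts at $z=0$, and use the moving coordinates $\zeta=z-\gamma(t)$. Define
\begin{equation}\label{Omega}
\Omega(r,t)=\frac{2}{\pi J(\gamma(t))}\int_{H_{2\rho}\setminus H_r}\frac{w_1w_2}{|w|^4}\,(J\theta)(\gamma(t)+w,t)\,dw .
\end{equation}
The next lemma takes the place of both the symmetry and the sign condition of earlier constructions.

\begin{lemma}[Key Lemma]\label{keylemma}
There are $\eps\in(0,1]$, $\beta_0>0$ and $K$, depending only on $D$, with the following property. Assume \eqref{data} with $\beta\le\beta_0$, and assume $\theta_0\le\eps$. Then for $0\le t\le\beta^{-1/3}$:
\begin{enumerate}
\item[(a)] $\om=1+\theta$ on $S$;
\item[(b)] every fluid particle with $0<|\zeta|\le\rho$ satisfies
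\begin{equation}\label{relative}
\big|\dot\zeta-\Omega(|\zeta|,t)(-\zeta_1,\zeta_2)\big|\le K|\zeta| ;
\end{equation}
\item[(c)] $\operatorname{supp}\theta(t)\subset\{|\zeta|<\rho,\ \zeta_1>0\}$.
\end{enumerate}
In particular, the integrand in \eqref{Omega} is nonnegative.
\end{lemma}

\begin{proof}
Along any trajectory, $\frac d{dt}\psi_*=\nabla^\perp\varphi\cdot\nabla\psi_*$. By Proposition~\ref{stable},
\begin{equation}\label{drift}
|\psi_*(\Phi_t(x))-\psi_*(x)|\le C\beta^{3/4}t\le C\beta^{5/12}.
\end{equation}
By \eqref{shear}, if $\beta$ is small, a particle that lies in $S$ at time $t$ started in $\{\psi_*\ge-h^2\}$. There $\om_*=1$, and (a) follows.

Thus $\Delta_z\varphi=J\theta$ on $S$. Apply Lemma~\ref{expansion} to $\varphi$, with center $\gamma(t)$. Using \eqref{chart}, the smoothness of $J^{-1}$ and Proposition~\ref{stable}, we obtain for $0<|\zeta|\le\rho$
\begin{equation}\label{split}
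\dot\zeta=V(\gamma+\zeta)-V(\gamma)+\Omega(|\zeta|,t)(-\zeta_1,\zeta_2)+e,\qquad|e|\le C(\eps+\beta^{3/4})|\zeta| .
\end{equation}
We fix $\eps$, and take $\beta_0$ small, so that $|e|\le|\zeta|/4$. Since $V$ is Lipschitz, this proves (b).

Now consider a particle that starts in $\operatorname{supp}\theta_0$. Initially $|\psi_*|\le C\beta$. By \eqref{drift}, \eqref{shear} and continuity, the particle stays in $S$ and satisfies $z_2\le C\beta^{5/12}$. To control its tangential position, lift $z_1$ and $\gamma_1$ to $\R$ and put
\[
\tau(s)=\int_0^s\frac{ds'}{V_1(s',0)} .
\]
This is a bi-Lipschitz map of $\R$, by Proposition~\ref{steady}. Since $\dot z_1=V_1(z_1,0)+O(\beta^{5/12})$, we have $\frac d{dt}\tau(z_1)=1+O(\beta^{5/12})$. The same holds for $\gamma_1$. Therefore
\[
|\zeta_1|\le C\beta+C\beta^{5/12}t\le C\beta^{1/12},
\]
and $|\zeta|<\rho$ if $\beta_0$ is small.

Initially $\zeta_1>0$. Suppose that $\zeta_1$ vanishes for the first time at some $t\le\beta^{-1/3}$. Then $\dot\zeta_1\le0$ at that time. Also $\zeta_2>0$, because distinct trajectories do not meet. The term containing $\Omega$ drops out of the first component of \eqref{split}, so \eqref{shear} gives
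\[
\dot\zeta_1\ge V_1(\gamma_1,\zeta_2)-V_1(\gamma_1,0)-\tfrac14\zeta_2\ge\tfrac14\zeta_2>0 .
\]
This contradiction proves (c).
\end{proof}

\section{The Proof of the Main Theorem}\label{proof}

\begin{proof}[Proof of Theorem~\ref{window}]
Let $\beta=1/B$, and let $\eps$ be as in Lemma~\ref{keylemma}. We will choose constants $c_1>0$, $A\ge1$ and $\ell_0\ge1$ in this order, depending only on $D$.

Take $\chi\in C_c^\infty((0,2)\times(-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on a neighborhood of $[e^{-\ell_0},1]\times[0,1]$. Set
\[
\theta_0(z)=\eps\chi(z/\beta).
\]
The datum $\om_0=\om_*+\theta_0$ has the bounds required in the theorem. Lemma~\ref{keylemma} applies on $[0,T]$, where $T=B^{1/3}$, and its constants do not depend on $\chi$. In particular
\begin{equation}\label{mono}
\Omega(r,t)\ge0,\qquad0\le\Omega(r,t)-\Omega(r',t)\le C\log(r'/r)\qquad(0<r\le r'\le2\rho).
\end{equation}

Define $b$, $\ell$ and $a$ on $[0,T]$ by
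\[
\frac{\dot b}b=-\Omega(b,t)-A,\quad b(0)=\beta,\qquad\ell(t)=\ell_0e^{c_1t/2},\qquad a=be^{-\ell}.
\]
The function $\Omega$ is continuous, and Lipschitz in $\log r$. So $b$ is well defined, positive and decreasing. In the moving coordinates consider the compact region
\[
\OO_t=\{\zeta_1\ge a(t),\ \zeta_2\ge0,\ Q(\zeta,t)\le1\},\qquad Q(\zeta,t)=\frac{\zeta_2}{\zeta_1}+\frac{\zeta_1}{b(t)} .
\]
At a point of $\OO_t$ write $s=\zeta_1/b\in(0,1]$. Then $\zeta_2\le(1-s)\zeta_1$, and hence
\begin{equation}\label{size}
\zeta_1\le|\zeta|\le(2-s)\zeta_1\le\min\{2\zeta_1,b\}.
\end{equation}

We claim that $\theta(t)=\eps$ on $\OO_t$ for all $t\le T$. Let $Z$ be the closure in $\overline D$ of $\{\theta_0\ne\eps\}$. It is disjoint from $\OO_0$, and it suffices to show that $\Phi_t(Z)$ never meets $\OO_t$. Otherwise, by compactness, there is a first time $t>0$ at which a particle from $Z$ lies in $\OO_t$. At this time $\theta=\eps$ on $\OO_t$, by continuity. The particle was outside the region at all earlier times, so at time $t$ one of the following holds along its trajectory:
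\begin{equation}\label{alternative}
Q=1\ \text{ and }\ \frac{dQ}{dt}\le0,\qquad\text{or}\qquad\zeta_1=a\ \text{ and }\ \frac d{dt}\log\frac{\zeta_1}a\ge0 .
\end{equation}
We will exclude both.

The region $\OO_t$ contains the sector $\{2a\le|w|\le b/2,\ 0\le\arg w\le\pi/8\}$. The integrand in \eqref{Omega} is nonnegative everywhere, so we may keep only this sector. This gives
\[
\Omega(r,t)-\Omega(b,t)\ge c_1\log\frac b{4r}\qquad(a\le r\le b),
\]
where $c_1>0$ depends only on $\eps$ and $J$. This is our choice of $c_1$. At the position of the particle put $W=\Omega(|\zeta|,t)-\Omega(b,t)$. By \eqref{mono} and \eqref{size},
\begin{equation}\label{W}
c_1\log(1/s)-C\le W\le C\log(1/s),\qquad\Omega(|\zeta|,t)\ge W .
\end{equation}
In particular $sW\le C$. Next, \eqref{relative} and \eqref{size} give
\begin{equation}\label{rates}
\frac d{dt}\frac{\zeta_2}{\zeta_1}=2\Omega(|\zeta|,t)\frac{\zeta_2}{\zeta_1}+O(1),\qquad\frac d{dt}\log s=-W+A+O(1).
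\end{equation}
The constants in \eqref{W} and \eqref{rates} do not depend on $A$ or $\ell_0$.

Suppose that $Q=1$. Then $\zeta_2/\zeta_1=1-s$, and
\[
\frac{dQ}{dt}\ge2(1-s)W-sW+As-C\ge2c_1\log(1/s)+As-C_2 .
\]
Choose $s_0\in(0,1)$ with $2c_1\log(1/s_0)>C_2$, and then $A>C_2/s_0$. The right side is then positive for all $s\in(0,1]$. This excludes the first case in \eqref{alternative}.

Suppose that $\zeta_1=a$. Then $s=e^{-\ell}$, and
\[
\frac d{dt}\log\frac{\zeta_1}a=\frac d{dt}\log s+\dot\ell\le-c_1\ell+A+C_3+\frac{c_1}2\ell .
\]
This is negative if $c_1\ell_0>2(A+C_3)$. The second case is excluded as well, and the claim is proved.

It follows that $\om=1+\eps$ at the boundary point $\zeta=(a(t),0)$. By Lemma~\ref{keylemma}, $\om=1$ at $\zeta=0$. So for each $t\le T$ the vorticity changes by $\eps$ along an arc of $\Sigma$ of length at most
\begin{equation}\label{arc}
Ca(t)\le CB^{-1}\exp\big(-\ell_0e^{c_1t/2}\big).
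\end{equation}
For $\ell_0$ large enough, this gives the theorem with $c=c_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given a large $t$, define $B$ by $t=C_kB^{k+1/3}$, and put $\lambda=(C_kB^k)^{-1}$. Let $u$ be the solution just constructed. Then $\lambda u(x,\lambda\,\cdot)$ is a solution that is admissible in the definition of $\Gamma_k$, and $\lambda t=B^{1/3}$. At time $t$ its vorticity changes by $\lambda\eps$ along an arc whose length is bounded by \eqref{arc} at time $B^{1/3}$. Hence, with $c$ now depending on $k$ too,
\[
\Gamma_k(t)\ge c\lambda\exp\big(\min\{k,1\}\,e^{c_1B^{1/3}/2}\big).
\]
Since $\lambda\ge1/t$ and $B^{1/3}=(t/C_k)^{1/(1+3k)}$, this implies \eqref{mainest}.
\end{proof}

\section{Growth for All Times in the Odd Class}\label{odd}

Let $D$ be as in Theorem~\ref{generic}, and let $D^+=D\cap\{x_1>0\}$. The axis meets $\partial D$ at a lower point $P$ and an upper point $P'$. We choose the Riemann map to respect the symmetry, so that $P$ and $P'$ are $z=(0,0)$ and $z=(\pi,0)$, and $D^+$ corresponds to $0<z_1<\pi$. Oddness is preserved by the evolution. Hence $\psi=0$ on $\partial D^+$, and $D^+$ is invariant under the flow. Theorem~\ref{generic} will follow from a criterion in which the vorticity may be negative on nearly all of $D^+$.

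\begin{proposition}\label{criterion}
Let $m\ge0$, $0<\mu\le M$ and $d>0$, with $M+m<2\mu$. There are $\eta,r_1>0$ with the following property. Suppose that $\om_0\in X$ satisfies
\begin{enumerate}
\item[(i)] $-m\le\om_0\le M$ on $D^+$;
\item[(ii)] $\om_0\ge0$ at the points of $D^+$ within distance $d$ of $\partial D^+$;
\item[(iii)] $\om_0\ge\mu$ on $\{x\in\overline D:|x-P|\le r,\ x_1\ge\eta r\}$ for some $0<r\le r_1$.
\end{enumerate}
Then $\|\nabla\om(t)\|_{L^\infty}\ge\exp(e^{2\mu t/\pi})$ for all $t\ge0$.
\end{proposition}

In this section constants may depend on $D,m,M,\mu$ and $d$. Put
\[
\nu=\frac{M+m}\pi<\kappa=\frac{2\mu}\pi .
\]
Negative vorticity may reverse the hyperbolic flow at $P$. We will show that the adverse strain is at most of order $e^{\nu t}$, and then construct a region that survives it and creates strain of order $e^{\kappa t}$.

For a boundary point $(\alpha,0)$, set
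\[
\Omega_\alpha(r,t)=\frac2\pi\int_{H_{2\rho}\setminus H_r}\frac{w_1w_2}{|w|^4}\,\om\big((\alpha,0)+w,t\big)\,dw .
\]
The first part of the next lemma is a form of \cite[Lemma 2.1]{Z2}. Here the value of the constant in front of the logarithms matters. Let $g(x)=x_1g_0(x)$, where $g_0$ is smooth, positive in $D$, and vanishes on $\partial D$ with nonzero gradient. Normalize so that $g\le1$ on $D^+$.

\begin{lemma}\label{flux}
Assume {\rm(i)}. Trajectories in $D^+$ with $|z|\le\rho$ satisfy
\begin{equation}\label{aniso}
\Big|\frac{\dot z_1}{z_1}+\Omega_0(|z|,t)\Big|\le\nu\log_+\frac{z_2}{z_1}+C,\qquad
\Big|\frac{\dot z_2}{z_2}-\Omega_0(|z|,t)\Big|\le\nu\log_+\frac{z_1}{z_2}+C .
\end{equation}
The first inequality also holds when $z_2=0<z_1$. All trajectories in $D^+$ satisfy
\begin{equation}\label{gbound}
\Big|\frac d{dt}\log g\Big|\le\nu\log\frac1g+C .
\end{equation}
\end{lemma}

\begin{proof}
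We omit $t$. Let $v=J^{-1}\nabla_z^\perp\psi$. Since $\nabla\psi$ is bounded and $J$ is Lipschitz, Lemma~\ref{expansion} gives
\begin{equation}\label{general}
v\big((\alpha,0)+\zeta\big)-v(\alpha,0)=\Omega_\alpha(|\zeta|)(-\zeta_1,\zeta_2)+O(|\zeta|).
\end{equation}
Taking $\alpha=z_1$, we get
\begin{equation}\label{height}
\dot z_2/z_2=\Omega_{z_1}(z_2)+O(1).
\end{equation}
Since $\int_0^{\pi/2}\sin\phi\cos\phi\,d\phi=\frac12$, a half-annulus with radii $r<r'$ that lies in $D^+$ contributes at most $\nu\log(r'/r)$ to $|\Omega_\alpha|$.

Let $|z|\le\rho$ and $z_2\le z_1$. Since $v(0)=0$, \eqref{general} with $\alpha=0$ gives the first inequality in \eqref{aniso}. For the second, the observation on half-annuli shows that
\[
|\Omega_{z_1}(z_2)-\Omega_{z_1}(z_1)|\le\nu\log(z_1/z_2).
\]
Moreover $\Omega_{z_1}(z_1)=\Omega_0(|z|)+O(1)$. Indeed, the kernels centered at $0$ and at $(z_1,0)$ differ by $O(z_1|w|^{-3})$ for $|w|>2z_1$, and the remaining regions contribute $O(1)$. With \eqref{height}, this proves \eqref{aniso} for $z_2\le z_1$.

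For $z_1\le z_2$, extend $\psi$ and $\om$ oddly, and $J$ evenly, across $z_2=0$. Apply the same argument to $\psi(z_2,z_1)$. This function is again odd in both variables, and the exchange of variables leaves $\Omega_0$ and the bounds (i) unchanged. This completes the proof of \eqref{aniso}.

Near $P$, the function $g/(z_1z_2)$ is smooth and positive. Adding the two estimates in \eqref{aniso} thus gives \eqref{gbound} there. The same argument applies near $P'$. Near the rest of $\partial D$, \eqref{gbound} follows from \eqref{height} and the observation on half-annuli. Near the rest of the axis it follows in the same way, by applying Lemma~\ref{expansion} in the original coordinates to the half-plane $x_1>0$. Away from $\partial D^+$ the left side of \eqref{gbound} is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Write $\Omega[s]=\Omega_0(e^{-s},t)$. This function is Lipschitz in $s$. By (ii), \eqref{gbound} and Gronwall's lemma, the particles of $D^+$ with negative vorticity satisfy $\log(1/g)\le Ce^{\nu t}$. They therefore stay at distance at least $\exp(-Ce^{\nu t})$ from $P$. By oddness, $\Omega_0$ is twice the corresponding integral over the first quadrant. Hence
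\begin{equation}\label{adverse}
\Omega[s]\ge-N(t)\quad\text{for all }s\ge\log(1/\rho),\qquad N(t):=N_0e^{\nu t},
\end{equation}
for some constant $N_0>0$.

Let $A$ and then $\ell_0$ be large constants. Define $\ell$, $R$ and $L$ by
\[
\dot\ell=\kappa\ell-10N-2A,\quad\ell(0)=\ell_0,\qquad\dot R=\Omega[R]+10N+A,\quad R(0)=\log\frac{C_4}r,\qquad L=R+\ell ,
\]
where $C_4$ is a large constant depending on $D$. Then $R$ is increasing, and $\dot L=\Omega[R]+\kappa\ell-A$. Since $\nu<\kappa$, for large $\ell_0$ we have
\begin{equation}\label{ell}
\ell(t)\ge\tfrac12\ell_0e^{\kappa t},\qquad\kappa\ell(t)\ge3N(t)\qquad(t\ge0).
\end{equation}
We use the variables $p=-\log z_1$ and $q=-\log z_2$, with $q=\infty$ on $\Sigma$. Let $\OO_t$ be the compact region on which the four functions
\[
f_1=R-p,\qquad f_2=p-L,\qquad f_3=p-q-\tfrac14(q-R),\qquad f_4=p-q-\tfrac14(L-q)
\]
are nonpositive. On $\OO_t$ we have $p,q\ge R$. If $r_1$ and $\eta$ are small, then $\OO_t\subset\{|z|\le\rho\}$, and (iii) gives $\om_0\ge\mu$ on a neighborhood of $\OO_0$.

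We claim that $\om(t)\ge\mu$ on $\OO_t$ for all $t$. If not, we argue as in Section~\ref{proof}. There is a first time at which a particle from the closure of $\{\om_0<\mu\}$ lies in $\OO_t$. At this time $\om\ge\mu$ on $\OO_t$, and for some $j$ we have $f_j=0$ and $\dot f_j\le0$ along the trajectory.

For $R\le s\le L-1$, the points of the quarter circle $|z|=e^{-s}$ that lie outside $\OO_t$ satisfy
\[
z_1/z_2\le\exp\big(-\tfrac14\min\{s-R,\,L-1-s\}\big).
\]
The integral of the right side in $s$ is bounded. Consequently
\begin{equation}\label{lower}
\Omega[s]\ge\Omega[R]+\kappa(s-R)-C\qquad(R\le s\le L).
\end{equation}
In \eqref{aniso} we may replace $\Omega_0(|z|,t)$ by $\Omega[\min\{p,q\}]$. We now check the four cases. The constants $C$ below do not depend on $A$ or $\ell_0$.

If $f_1=0$, then $q\ge p=R$, and $\dot f_1\ge\dot R-\Omega[R]-C\ge A-C$.

If $f_2=0$, then $f_4\le0$ gives $q\ge p=L$, and $\dot f_2\ge\Omega[L]-\dot L-C\ge A-C$.

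If $f_3=0$, then $p-q=\frac14(q-R)\ge0$. By \eqref{aniso}, \eqref{lower} and \eqref{adverse},
\[
\dot f_3\ge\tfrac94\Omega[q]-\tfrac\nu4(q-R)+\tfrac14\dot R-C\ge\tfrac52\big(\Omega[R]+N\big)+\tfrac14A-C\ge\tfrac14A-C .
\]

If $f_4=0$, then $f_2\le0$ and $f_3\le0$ give $R+\frac\ell2\le q\le L$. So $0\le p-q\le\frac\ell8$. Using \eqref{ell} as well, we find
\[
\dot f_4\ge\tfrac74\Omega[q]-\tfrac\nu8\ell-\tfrac14\dot L-C\ge\tfrac32\Omega[R]+\tfrac12\kappa\ell+\tfrac14A-C\ge\tfrac14A-C .
\]

For large $A$ we get $\dot f_j>0$ in each case, and the claim follows. Thus $\om\ge\mu$ at $z=(e^{-L},0)$, while $\om=0$ at $P$. Since $L\ge\ell$, the proposition follows from \eqref{ell} if $\ell_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
Let $U$ be the interior in $X$ of the set of data with the stated growth. It suffices to approximate a smooth odd function $\tilde\om$ by elements of $U$. Fix $\Lambda>\|\tilde\om\|_{L^\infty}$. Choose $m>\|\tilde\om\|_{L^\infty}$ and $\mu<\Lambda<M$ so that
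\[
M+m<2\mu,\qquad\tfrac2\pi\mu\ge\big(\tfrac2\pi-\delta\big)M .
\]
Let $\chi$ be a smooth cutoff, even in $x_1$, that equals $1$ within distance $d$ of $\partial D$ and of the axis, and vanishes at distance more than $2d$ from them. Put $\om_1=(1-\chi)\tilde\om+\chi c_0x_1$, where $c_0>0$ and $c_0|x_1|\le\Lambda$ on $D$.

Take $\eta$ and $r_1$ from Proposition~\ref{criterion}, and let $r\le\min\{r_1,d/2\}$. Let $\chi_r$ be a radial cutoff that equals $1$ on $B_r(P)$ and is supported in $B_{2r}(P)$. Let $\sigma$ be smooth, odd and nondecreasing, with $\sigma'(0)>0$ and $\sigma=1$ on $[1,\infty)$. Set
\[
\om_0=(1-\chi_r)\om_1+\Lambda\chi_r\,\sigma\big(x_1/(\eta r)\big).
\]
Then (i) and (iii) hold with strict inequalities, and $\om_0\ge c'x_1$ on the set in (ii) for some $c'>0$. Every $w\in X$ satisfies $|w(x)|\le C\|w\|_{C^1}|x_1|$. So (i)--(iii) hold on a neighborhood of $\om_0$ in $X$, and the data in this neighborhood are bounded by $M$. Hence $\om_0\in U$.

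Finally, $|\om_0-\tilde\om|\le2\Lambda$, and the two functions differ on a set of area $O(d)$. Letting $d\to0$ completes the proof.
\end{proof}

\section{Discussion}

Theorem~\ref{main} shows that the second exponential in the Wolibner--H\"older estimate is forced by the mere presence of a boundary. The proof uses no stagnation point of the background flow and no special boundary point. The small scales form at a particle that keeps circling the domain.

The restriction $t\le B^{1/3}$ enters only in Lemma~\ref{keylemma}. It ensures that interior fluid of different vorticity does not reach the strip $S$, and that the added vorticity does not come back to the marked particle from the other side. The argument of Section~\ref{proof} applies for as long as the conclusions of that lemma hold. We have not tried to optimize the exponent $1/3$.

To obtain one solution growing for all times in an arbitrary domain, one would have to control the adverse strain created by the returning fluid. Section~\ref{odd} does this in the odd class. There the reflection doubles the jump of vorticity at $P$, while the approach of adverse fluid to $\partial D^+$ is governed by the oscillation on $D^+$ alone. This is the inequality $M+m<2\mu$. We do not have a substitute for this margin without symmetry, and we leave the all-time problem in a general bounded domain open. Our arguments rely on the boundary throughout, and do not address the torus or the whole plane.

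\begin{thebibliography}{99}

\bibitem{AS} T.~Alazard and A.~R.~Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.

\bibitem{Arn} V.~I.~Arnold, \emph{An a priori estimate in the theory of hydrodynamic stability}, Izv. Vyssh. Uchebn. Zaved. Mat. (1966), no.~5, 3--5.

\bibitem{CZ} X.~Chen and Z.~Zhang, \emph{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.

\bibitem{Den1} S.~Denisov, \emph{Infinite superlinear growth of the gradient for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst. {\bf 23} (2009), 755--764.

\bibitem{Den2} S.~Denisov, \emph{Double exponential growth of the vorticity gradient for the two-dimensional Euler equation}, Proc. Amer. Math. Soc. {\bf 143} (2015), 1199--1210.

\bibitem{DEJ} T.~D.~Drivas, T.~M.~Elgindi and I.-J.~Jeong, \emph{Twisting in Hamiltonian flows and perfect fluids}, Invent. Math. {\bf 238} (2024), 331--370.

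\bibitem{Elg} T.~M.~Elgindi, \emph{Remarks on functions with bounded Laplacian}, arXiv:1605.05266.

\bibitem{GT} D.~Gilbarg and N.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Hol} E.~H\"older, \emph{\"Uber die unbeschr\"ankte Fortsetzbarkeit einer stetigen ebenen Bewegung in einer unbegrenzten inkompressiblen Fl\"ussigkeit}, Math. Z. {\bf 37} (1933), 727--738.

\bibitem{JYZ} I.-J.~Jeong, Y.~Yao and T.~Zhou, \emph{Superlinear gradient growth for 2D Euler equation without boundary}, arXiv:2507.15739.

\bibitem{Kato} T.~Kato, \emph{On classical solutions of the two-dimensional non-stationary Euler equation}, Arch. Rational Mech. Anal. {\bf 25} (1967), 188--200.

\bibitem{KS} A.~Kiselev and V.~\v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two dimensional Euler equation}, Ann. of Math. {\bf 180} (2014), 1205--1220.

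\bibitem{MSY} A.~Morgulis, A.~Shnirelman and V.~Yudovich, \emph{Loss of smoothness and inherent instability of 2D inviscid fluid flows}, Comm. Partial Differential Equations {\bf 33} (2008), 943--968.

\bibitem{Nad} N.~S.~Nadirashvili, \emph{Wandering solutions of the two-dimensional Euler equation}, Funct. Anal. Appl. {\bf 25} (1991), 220--221.

\bibitem{Pom} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{Wol} W.~Wolibner, \emph{Un th\'eor\`eme sur l'existence du mouvement plan d'un fluide parfait, homog\`ene, incompressible, pendant un temps infiniment long}, Math. Z. {\bf 37} (1933), 698--726.

\bibitem{Xu} X.~Xu, \emph{Fast growth of the vorticity gradient in symmetric smooth domains for 2D incompressible ideal flow}, J. Math. Anal. Appl. {\bf 439} (2016), 594--607.

\bibitem{Yud} V.~I.~Yudovich, \emph{On the loss of smoothness of the solutions of the Euler equations and the inherent instability of flows of an ideal fluid}, Chaos {\bf 10} (2000), 705--719.

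\bibitem{Z1} A.~Zlato\v s, \emph{Exponential growth of the vorticity gradient for the Euler equation on the torus}, Adv. Math. {\bf 268} (2015), 396--403.

\bibitem{Z2} A.~Zlato\v s, \emph{Maximal double-exponential growth for the Euler equation on the half-plane}, arXiv:2507.04198.

\end{thebibliography}
\end{document}
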